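\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath,amsfonts}

\title{The complex $S$-inequality under a lower Ricci bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\maketitle

\begin{abstract}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ with $\Ric\omega\geq(n+1)\omega$ and normalized volume $\mu$. We prove that every $\omega$-plurisubharmonic function $\varphi$ satisfies
\[
\int_X\big(1-e^{-(n+1)\varphi}\big)_+\dd\mu\leq\mu(\varphi>0)^{1+1/n},
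\]
with equality for linear forms on projective space. This gives the complex $S$-inequality on the cone over every such manifold, and in particular for all balanced pseudoconvex domains in $\C^{n+1}$. It also shows that, among these manifolds, projective space is extremal for the exponential integrals of Tian, for reverse H\"older and Wehrl-type inequalities, and for the size of the Bergman kernel at every point and in every degree.
\end{abstract}

\section{Introduction}\label{sec.intro}

How slowly can the Gaussian measure of a set grow under dilation? For symmetric convex sets in $\R^n$ the answer is the $S$-inequality of R.~Lata\l a and K.~Oleszkiewicz \cite{LO}: among sets of a given measure, strips are the slowest. A.~Pe\l czy\'nski conjectured that cylinders play the same role for convex rotationally symmetric sets in complex space. T.~Tkocz \cite{Tko} proved this as long as the measures stay below a constant $c>0.64$. P.~Nayar and T.~Tkocz \cite{NT} proved the inequality for complete Reinhardt sets, which include the unit balls of unconditional norms.

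We show that neither convexity nor the linear structure is needed. The complex $S$-inequality is a case of a comparison theorem of L\'evy--Gromov type in K\"ahler geometry, whose model is the projective space $\PP^n$. If $X$ is compact of dimension $n$, $\Ric\omega\geq(n+1)\omega$, $\mu$ is the normalized volume and $\omega+\ddb\varphi\geq0$, then
\begin{equation}\label{eq.main}
\int_X\big(1-e^{-(n+1)\varphi}\big)_+\dd\mu\leq\mu(\varphi>0)^{1+1/n}.
\end{equation}
For $X=\PP^n$ this yields the $S$-inequality for all balanced pseudoconvex domains, and so contains Pe\l czy\'nski's conjecture. For general $X$ it gives the optimal comparison of moments of $e^\varphi$. Two instances are
\begin{equation}\label{eq.alpha}
\sup_X\varphi-\int_X\varphi\dd\mu\leq\sum_{j=1}^n\frac1j,
\qquad
\int_Xe^{-\alpha(\varphi-\sup\varphi)}\dd\mu\leq\prod_{j=1}^n\frac{j}{j-\alpha},
\end{equation}
where $0<\alpha<1$. A third is that every holomorphic section $f$ of a Hermitian bundle with curvature at most $d\,\omega$, where $d>0$ is a real number, satisfies
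\begin{equation}\label{eq.bergman}
\sup_X|f|^2\leq\binom{n+d}{n}\int_X|f|^2\dd\mu .
\end{equation}
In these three bounds equality occurs on $\PP^n$ and, for $f\neq0$, on no other manifold.

Projective space was known to be extremal for several numerical invariants. K.~Fujita \cite{Fuj} showed that it has the largest volume among K\"ahler--Einstein Fano manifolds, and K.~Zhang \cite{Zha} extended this to a lower Ricci bound (see \cite{DS} for another proof). K.~Lyu and K.~Zhang \cite{LZ} recently proved that it maximizes $\dim H^0(X,-mK_X)$ among K-semistable Fano manifolds. Inequality \eqref{eq.bergman} is a pointwise statement whose integral gives the volume bound and, on K\"ahler--Einstein manifolds, the dimension bound. Similarly, finiteness of the exponential integral in \eqref{eq.alpha} on K\"ahler--Einstein manifolds is the bound of Fujita and Odaka \cite{FO} on Tian's $\alpha$-invariant, while \eqref{eq.alpha} gives the best bound for the integral itself. As far as we know, \eqref{eq.main} is new even on $\PP^n$, $n\geq2$, and \eqref{eq.alpha}, \eqref{eq.bergman} are new for general $X$.

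The closest analytic results concern spaces with many symmetries. E.~Lieb and J.~P.~Solovej \cite{LS} found the maximum of convex functionals of $L^2$-normalized homogeneous polynomials. Sharp estimates for superlevel sets were derived from isoperimetric inequalities by Nicola and Tilli \cite{NiT} and Kulikov \cite{Kul}; see \cite{Fra,KNOT} for $\PP^1$. That method needs geodesic balls of the model to be isoperimetric, which fails for large balls in $\PP^n$, $n\geq2$.

Our proof combines two known ideas. As in the approach of Bavard and Pansu \cite{BP} to isoperimetry, we examine the second variation at an extremizer. As in the complex Pr\'ekopa theorem \cite{Ber,CE}, we estimate this variation by H\"ormander's inequality for functions orthogonal to the holomorphic ones. There the orthogonality comes from a symmetry, and we have none. The new point is to extremize over sections of a line bundle, with a functional whose Euler--Lagrange equation is exactly the required orthogonality.

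Section \ref{sec.pre} fixes the notation and reduces the $S$-inequality to \eqref{eq.main}, which is proved in Section \ref{sec.res}. The appendix derives the inequalities for moments and convex functionals.

\section{Preliminaries}\label{sec.pre}

Throughout, $X$ is a compact connected complex manifold of dimension $n\geq1$, and $N=n+1$. For a K\"ahler form $\omega=i\sum\omega_{j\bar l}\,\mathrm{d}z_j\wedge\mathrm{d}\bar z_l$ we put $\Ric\omega=-\ddb\ln\det(\omega_{j\bar l})$ and $\mu=\omega^n/\int_X\omega^n$. We always assume that
\begin{equation}\label{eq.ric}
\Ric\omega\geq N\omega .
\end{equation}
A function $\varphi\colon X\to[-\infty,\infty)$, not identically $-\infty$, is \emph{$\omega$-psh} if $\varphi+\psi$ is plurisubharmonic for every local potential $\psi$ of $\omega$, that is, whenever $\ddb\psi=\omega$. Such a function is integrable and attains its maximum, which equals its essential supremum.

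The \emph{model} is $\PP^n$ with the form $\omega_0=\ddb\ln|z|^2$, $z\in\C^N$, its normalized volume $\mu_0$, and the function $\varphi_0=\ln(|z_1|^2/|z|^2)$. Here \eqref{eq.ric} is an equality, and
\begin{equation}\label{eq.model}
\mu_0(e^{\varphi_0}>r)=(1-r)_+^n\quad(r>0),\qquad
\int e^{p\varphi_0}\dd\mu_0=\prod_{j=1}^n\frac{j}{j+p}\quad(p>-1).
\end{equation}

On the \emph{cone} $X\times(0,\infty)$, with points $(x,r)$ and dilations $t(x,r)=(x,tr)$, consider the measure $\lambda=\mu\otimes 2Nr^{2N-1}\mathrm{d}r$ and the probability measures
\[
\mathrm{d}\nu=\frac{e^{-r^2/2}}{2^NN!}\dd\lambda,\qquad \mathrm{d}\beta=\mathbf 1_{\{r<1\}}\dd\lambda .
\]
With an $\omega$-psh function $\varphi$ we associate the domain
\[
K_\varphi=\{(x,r)\ |\ r^2e^{\varphi(x)}<1\}.
\]
In the model the cone is $\C^N\setminus\{0\}$ modulo the rotations $z\mapsto e^{i\theta}z$. The measures $\nu$ and $\beta$ become the standard Gaussian measure $\nu_0$ and the uniform measure $\beta_0$ on the unit ball. A balanced domain $K\subsetneq\C^N$ with Minkowski functional $h$ is pseudoconvex if and only if $\ln h$ is plurisubharmonic (see \cite{JP}). These domains are therefore precisely the sets $K_\varphi$, with $\varphi=\ln(h(z)^2/|z|^2)$. The \emph{cylinder} $C=\{z\in\C^N\ |\ |z_1|<R\}$ corresponds to $\varphi_0-2\ln R$.

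Extending the terminology of \cite{NT}, we say that $K$ \emph{supports the $S\C$-inequality for $\nu$} if, for every cylinder $C\subset\C^N$, the condition $\nu(K)=\nu_0(C)<1$ implies
\begin{equation}\label{eq.S}
\nu(tK)\geq\nu_0(tC)\quad(t\geq1),\qquad \nu(tK)\leq\nu_0(tC)\quad(0<t\leq1).
\end{equation}
The definition for $\beta$ is the same. In these terms the problem discussed in \cite{Tko,NT} reads as follows.

\begin{conj*}[Pe\l czy\'nski]
Convex rotationally symmetric subsets of $\C^N$ support the $S\C$-inequality for $\nu_0$.
\end{conj*}

Symmetry alone is not enough, since the set $\{|z_1|\leq|z_2|\}$ is invariant under dilations. Our goal is to prove \eqref{eq.S} for all sets $K_\varphi$ over all manifolds satisfying \eqref{eq.ric}. To this end define, for $s>0$,
\[
V(s)=\lambda\big(\{r^2<s\}\setminus K_\varphi\big)^{1/N}.
\]
By Fubini's theorem,
\begin{equation}\label{eq.V}
V(s)^N=\int_X(s^N-e^{-N\varphi})_+\dd\mu=\int_0^sNy^n\mu(ye^\varphi>1)\dd y .
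\end{equation}
Hence $V$ determines the law of $\varphi$, and $V$ vanishes near $0$. For the cylinder of radius $R$, \eqref{eq.model} gives $V(s)=(s-R^2)_+$. In particular, \eqref{eq.main} is an equality for $\varphi_0$ plus any constant.

As in \cite{KS,LO,NT}, the problem reduces to a differential inequality.

\begin{prop}\label{prop.growth}
Suppose that \eqref{eq.main} holds for $\varphi+c$, for all $c\in\R$. Then
\begin{equation}\label{eq.growth}
V(s)>0\quad\Longrightarrow\quad V(s')\geq V(s)+s'-s\quad\text{for } s'\geq s.
\end{equation}
Consequently, for every $R>0$ there is $s_*\in(0,\infty]$ such that
\begin{equation}\label{eq.cross}
\Delta(s):=V(s)^N-(s-R^2)_+^N
\end{equation}
is nonpositive for $s\leq s_*$ and positive for $s>s_*$.
\end{prop}

\begin{proof}
For $\varphi+\ln s$, inequality \eqref{eq.main} says that $V(s)^n\leq s^n\mu(se^\varphi>1)$. By \eqref{eq.V} this means $(V^N)'\geq NV^n$ almost everywhere. The function $V$ is nondecreasing and locally Lipschitz where it is positive, so \eqref{eq.growth} follows. Since $(s-R^2)_+$ is nonnegative and $1$-Lipschitz, once $V$ exceeds it, $V$ stays above it.
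\end{proof}

\begin{prop}\label{prop.S}
Under the assumption of Proposition \ref{prop.growth}, $K_\varphi$ supports the $S\C$-inequality for $\nu$ and for $\beta$. If equality holds in \eqref{eq.S} for $\nu$ and some $t\neq1$, then $\varphi+2\ln R$ has the same law as $\varphi_0$, where $R$ is the radius of $C$.
\end{prop}

\begin{proof}
Write $e^{-r^2/2}=\frac12\int_{r^2}^\infty e^{-s/2}\dd s$ and put $\tau=t^2/2$. A change of variables gives
\[
\nu_0(tC)-\nu(tK_\varphi)=\frac{\tau^{N+1}}{N!}\int_0^\infty\Delta(s)e^{-\tau s}\dd s .
\]
By assumption the integral vanishes for $\tau=1/2$. If $s_*=\infty$, this forces $\Delta\equiv0$, and the two laws agree. If $s_*<\infty$, the integral equals
\[
\int_0^\infty\Delta(s)e^{-s/2}\big(e^{-(\tau-1/2)s}-e^{-(\tau-1/2)s_*}\big)\dd s,
\]
which is negative for $t>1$ and positive for $t<1$.

For the ball we have $\beta_0(tC)-\beta(tK_\varphi)=t^{2N}\Delta(t^{-2})$, and the assumption is $V(1)=1-R^2>0$. Thus $s_*\geq1$, so $\Delta\leq0$ on $(0,1]$, while \eqref{eq.growth} gives $\Delta\geq0$ on $[1,\infty)$.
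\end{proof}

We shall use the following known results. For a positive $(1,1)$-form $\Theta$ with matrix $(\Theta_{j\bar l})$, the norm $|\cdot|_\Theta$ on $(1,0)$- and $(0,1)$-forms is defined by the inverse matrix.

\begin{enumerate}
\item[(H)] \emph{H\"ormander's estimate.} Let $M$ be a Stein manifold with a K\"ahler form $\omega$, not necessarily complete, and let $\psi$ be smooth with $\Theta=\Ric\omega+\ddb\psi>0$. If a smooth function $u\in L^2(e^{-\psi}\omega^n)$ is orthogonal to all holomorphic functions in this space, then
\[
\int_M|u|^2e^{-\psi}\omega^n\leq\int_M|\bar\partial u|^2_\Theta\, e^{-\psi}\omega^n .
\]
This is \cite[Th\'eor\`eme 4.1]{Dem} for $(n,1)$-forms with values in $K_M^{-1}$, because $u$ is the solution of $\bar\partial v=\bar\partial u$ of least norm.

\item[(T)] \emph{Bergman kernel asymptotics} \cite{Tia,Zel}. Let $L$ be a Hermitian holomorphic line bundle of positive curvature on $X$. If $(f_j)$ is an orthonormal basis of $H^0(X,L^\ell)$ for the induced $L^2$ product, then $\ell^{-n}\sum_j|f_j|^2$ tends uniformly to a positive constant as $\ell\to\infty$.

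\item[(R)] \emph{Demailly's regularization} (see \cite{BK}). Every $\omega$-psh function on $X$ is a decreasing limit of smooth $\omega$-psh functions.

\item[(Z)] \emph{Volume rigidity} \cite{Zha}. If \eqref{eq.ric} holds and $\int_X\omega^n\geq(2\pi)^n$, then $(X,\omega)$ is biholomorphically isometric to $(\PP^n,\omega_0)$. We need this only for the equality cases.
\end{enumerate}

\section{Main result}\label{sec.res}

\begin{thm}\label{thm.main}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n$ with $\Ric\omega\geq(n+1)\omega$. Then every $\omega$-psh function $\varphi$ satisfies
\[
\int_X\big(1-e^{-(n+1)\varphi}\big)_+\dd\mu\leq\mu(\varphi>0)^{1+1/n}.
\]
\end{thm}

We first prove a smoothed version for logarithms of holomorphic sections. In Lemmas \ref{lm.green}--\ref{lm.max} we fix a real number $k\geq4N$ and assume that $L$ is a Hermitian holomorphic line bundle with curvature $k\omega$. This means that $-\ddb\ln|f|^2=k\omega$ for local holomorphic sections $f$ without zeros.

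Define the following functions on $\R$:
\begin{gather*}
\chi(x)=2\ln(1+e^{kx/2}),\qquad m(x)=e^{Nx-\chi(x)},\\
A(x)=N\int_x^\infty m(y)\dd y,\qquad B(x)=A(x)+m(x).
\end{gather*}
For large $k$, the function $A$ approximates $(1-e^{Nx})_+$ and $B$ approximates $\mathbf 1_{\{x<0\}}$. We have
\begin{equation}\label{eq.AB}
A'=-Nm,\qquad B'=-m\chi' .
\end{equation}
In the variable $r=e^{-kx/2}$, with $\varepsilon=2N/k\leq1/2$,
\begin{equation}\label{eq.r}
m=\frac{r^{2-\varepsilon}}{(1+r)^2},\qquad A=\varepsilon\int_0^r\frac{y^{1-\varepsilon}}{(1+y)^2}\dd y .
\end{equation}
So $A$ and $B$ decrease from the common value
\[
\gamma_k=\Gamma(2-\varepsilon)\Gamma(1+\varepsilon)\leq1
\]
at $-\infty$ to the value $0$ at $+\infty$. Note that $\gamma_k\to1$ as $k\to\infty$.

Put $\xi=e^{kx/2}/(1+e^{kx/2})$. Then $\chi'=k\xi$, $\chi''=\frac12k^2\xi(1-\xi)$ and $m=e^{Nx}(1-\xi)^2$, and all three are positive and bounded. Since $k\geq4N$, we have $e^{2Nx}(1-\xi)\leq1$. Therefore
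\begin{equation}\label{eq.error}
\frac{m\chi'^2}{\chi''}=2e^{Nx}\xi(1-\xi)\leq2\big(e^{Nx}\xi(1-\xi)^2\big)^{1/3}=2\Big(\frac{m\chi'}{k}\Big)^{1/3}.
\end{equation}

For $f\in H^0(X,L)$ let $w=-\frac1k\ln|f|^2$, with values in $(-\infty,\infty]$, and let
\[
W(f)=\int_XA(w)\dd\mu,\qquad P(f)=\int_XB(w)\dd\mu .
\]
The variable $r$ in \eqref{eq.r} is then $|f|$. If $f\neq0$, the set $M=\{f\neq0\}$ has full measure. On $M$ the function $w$ is smooth, has compact sublevel sets and satisfies $\ddb w=\omega$. In particular $M$ is Stein. We write $Q=|\partial w|_\omega^2$ and
\[
g=\int_Mm(w)\dd\mu,\quad a=\int_M(m\chi')(w)\dd\mu,\quad b=\int_M\big(m(\chi'^2-\chi'')\big)(w)\dd\mu .
\]

\begin{lm}\label{lm.green}
If $f\neq0$, then $\int_M(m\chi')(w)\,Q\dd\mu=nP(f)$.
\end{lm}

\begin{proof}
Let $h\geq0$ be continuous with compact support in $\R$, and let $G''=h$ with $G=0$ near $+\infty$. Then $G(w)$ is of class $C^2$ and has compact support in $M$. The $\omega$-trace of $\ddb G(w)$ is $h(w)Q+nG'(w)$, and its integral vanishes by Stokes' theorem. Hence
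\[
\int_Mh(w)Q\dd\mu=n\int_M\int_w^\infty h(y)\dd y\dd\mu .
\]
By monotone convergence this holds for every continuous $h\geq0$. Take $h=m\chi'=-B'$.
\end{proof}

The next lemma is the only step in which the curvature assumption is used.

\begin{lm}\label{lm.horm}
Let $f\neq0$ and $c\in\R$ be such that the function $u=1-c\chi'(w)$ satisfies
\begin{equation}\label{eq.EL}
\int_Mu\,\frac{\eta}{f}\,m(w)\dd\mu=0\qquad\text{for all }\eta\in H^0(X,L).
\end{equation}
Then $g=ca$, and for every $\zeta\in\R$
\begin{equation}\label{eq.horm}
c^2b-g+2\zeta g\leq\zeta^2\Big(nP(f)+2(a/k)^{1/3}\Big).
\end{equation}
\end{lm}

\begin{proof}
The choice $\eta=f$ gives $g=ca$. Below, $m$, $\chi'$ and $\chi''$ are evaluated at $w$.

Let $h$ be holomorphic on $M$ with $\int_M|h|^2m\dd\mu<\infty$. Since $|f|$ is bounded, \eqref{eq.r} shows that $m\geq\mathrm{const}\cdot|f|^2$ with a positive constant. Thus $hf$ is a square integrable holomorphic section of $L$ over $M$, and so it extends holomorphically across the analytic set $\{f=0\}$. In other words, $h=\eta/f$ for some $\eta\in H^0(X,L)$. By \eqref{eq.EL}, the bounded real function $u$ is orthogonal in $L^2(M,m\,\mu)$ to \emph{all} holomorphic functions of this space.

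We apply (H) with $\psi=\chi(w)-Nw$, so that $e^{-\psi}=m$. By \eqref{eq.ric},
\[
\Theta=\Ric\omega-N\omega+\chi'\omega+\chi''\,i\partial w\wedge\bar\partial w\geq\chi'\omega+\chi''\,i\partial w\wedge\bar\partial w>0 .
\]
As $\bar\partial u=-c\chi''\bar\partial w$, we get
\[
|\bar\partial u|_\Theta^2\leq\frac{(c\chi'')^2Q}{\chi'+\chi''Q}\leq\frac{(\zeta\chi')^2Q}{\chi'}+\frac{(c\chi''-\zeta\chi')^2}{\chi''},
\]
where the second step is the Cauchy--Schwarz inequality for the splitting $c\chi''=\zeta\chi'+(c\chi''-\zeta\chi')$. So (H) gives
\[
\int_M(1-c\chi')^2m\dd\mu\leq\int_M\Big(\zeta^2\chi'Q+c^2\chi''-2c\zeta\chi'+\zeta^2\frac{\chi'^2}{\chi''}\Big)m\dd\mu .
\]
After rearranging and using Lemma \ref{lm.green}, this reads
\[
g-2ca+c^2b+2\zeta ca\leq\zeta^2\Big(nP(f)+\int_M\frac{m\chi'^2}{\chi''}\dd\mu\Big).
\]
By \eqref{eq.error} and Jensen's inequality the last integral is at most $2(a/k)^{1/3}$. Substituting $ca=g$ we obtain \eqref{eq.horm}.
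\end{proof}

Now we maximize the deficit in the smoothed inequality.

\begin{lm}\label{lm.max}
For every $f\in H^0(X,L)$,
\[
D(f):=W(f)^{n/N}-P(f)\leq\max\big\{1-\gamma_k,\ 2k^{-1/3}\big\}.
\]
\end{lm}

\begin{proof}
By \eqref{eq.r}, as functions of $r\geq0$ both $A$ and $B$ are of class $C^1$ with zero derivative at $0$. Hence $W$ and $P$ are $C^1$ functions on the finite-dimensional space $H^0(X,L)$, and they may be differentiated under the integral sign.

Suppose that $\|f_j\|\to\infty$ for some norm on this space. Along a subsequence $f_j/\|f_j\|$ converges to a nonzero section, so $|f_j|\to\infty$ almost everywhere and $D(f_j)\to\gamma_k^{n/N}-\gamma_k\leq1-\gamma_k$. Also $D(0)=0$. We may assume that $\sup D>1-\gamma_k$. Then the supremum is positive and is attained at some $f\neq0$. Fix this $f$ and put
\[
y=W(f)^{1/N}\in(0,1],\qquad c=y/n .
\]

We begin with the first variation. In the direction $\eta$, the derivative of $w$ on $M$ is $-\frac2k\operatorname{Re}(\eta/f)$. By \eqref{eq.AB}, the derivative of $D$ is
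\[
\frac{2}{kc}\int_M\big(1-c\chi'(w)\big)\operatorname{Re}(\eta/f)\,m(w)\dd\mu .
\]
It vanishes for $\eta$ and for $i\eta$. Thus \eqref{eq.EL} holds and Lemma \ref{lm.horm} applies.

For the second variation we use only the curve $t\mapsto e^{kt/2}f$, which replaces $w$ by $w-t$. All the integrands and their derivatives are bounded. Denoting derivatives in $t$ by dots, we find
\[
\dot W=Ng,\qquad\dot P=a,\qquad\dot g=a-Ng,\qquad\dot a=b-Na .
\]
Hence $\dot D=ngW^{-1/N}-a$, and at $t=0$
\[
0\geq\ddot D=\frac{n(a-Ng)}{y}-\frac{ng^2}{y^{n+2}}-b+Na=\frac ac-\frac{ng^2}{y^{n+2}}-b,
\]
where we used $g=ca$. Multiplying by $c^2$ gives
\[
c^2b-g\geq-\zeta g,\qquad\text{where }\zeta=\frac{g}{ny^n}>0 .
\]

With this $\zeta$, inequality \eqref{eq.horm} yields
\[
ny^n=g/\zeta\leq nP(f)+2(a/k)^{1/3},
\]
that is, $nD(f)\leq2(a/k)^{1/3}$. Finally, $g\leq P(f)<y^n$, because $m\leq B$ and $D(f)>0$. So $a=ng/y\leq n$, and $D(f)\leq2k^{-1/3}$.
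\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
It suffices to show that every $\omega$-psh function satisfies
\begin{equation}\label{eq.closed}
\Big(\int_X(1-e^{-N\varphi})_+\dd\mu\Big)^{n/N}\leq\mu(\varphi\geq0),
\end{equation}
since we can apply this to $\varphi-\delta$ and let $\delta\downarrow0$.

\emph{Step 1.} Assume that $\varphi$ is smooth, that $\omega+\ddb\varphi>0$, and that $k_0\omega$ is the curvature of a Hermitian line bundle $L_0$ for some $k_0>0$. Let $L=L_0^\ell$ and $k=\ell k_0$. Applying (T) to the metric $|\cdot|^2e^{-k_0\varphi}$, we find sections $f_j$ of $L$ such that $\frac1k\ln\sum_j|f_j|^2\to\varphi$ uniformly as $\ell\to\infty$.

Consider $f=\sum_jZ_jf_j$, where the $Z_j$ are independent standard complex Gaussian variables with $\mathbb E|Z_j|^2=1$. At every point of $X$ the ratio $|f|^2/\sum_j|f_j|^2$ is a standard exponential variable. So the expected $L^1(\mu)$ norm of its logarithm is an absolute constant. We can therefore choose one section $f_{(k)}$ for each $k$ so that $\frac1k\ln|f_{(k)}|^2\to\varphi$ in $L^1(\mu)$, and almost everywhere along a subsequence.

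As $k\to\infty$, we have $m\to e^{Nx}\mathbf 1_{\{x<0\}}$ in $L^1(\R)$, by dominated convergence with the bound $m\leq e^{-N|x|}$. Hence $A\to(1-e^{Nx})_+$ uniformly. Moreover $0\leq B\leq1$, and $B\to0$ uniformly on $[\delta,\infty]$ for every $\delta>0$. Along the subsequence we obtain
\[
W(f_{(k)})\to\int_X(1-e^{-N\varphi})_+\dd\mu,\qquad\limsup P(f_{(k)})\leq\mu(\varphi\geq0).
\]
Now Lemma \ref{lm.max} gives \eqref{eq.closed}.

\emph{Step 2.} We remove the assumption on $\omega$. By \eqref{eq.ric} the bundle $K_X^{-1}$ is positive, so $H^{0,2}(X)=0$ by Kodaira's vanishing theorem. Thus every class in $H^2(X,\R)$ has type $(1,1)$, and there are K\"ahler forms $\omega_j\to\omega$ in $C^\infty$ with classes in $2\pi H^2(X,\mathbb Q)$. A positive multiple of each $\omega_j$ is the curvature of a Hermitian holomorphic line bundle.

Choose $t_j\to1$ with $\Ric\omega_j\geq Nt_j\omega_j$. Scaling does not change the Ricci form, so $t_j\omega_j$ satisfies \eqref{eq.ric}. If $\varphi$ is smooth and $\omega+\ddb\varphi>0$, then Step 1 applies to $t_j\omega_j$ and $\varphi$ for large $j$. The normalized volumes converge to $\mu$ in total variation, so \eqref{eq.closed} holds for $\omega$.

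\emph{Step 3.} For a general $\varphi$, take $\varphi_j\downarrow\varphi$ as in (R). Step 2 applies to the functions $(1-1/j)\varphi_j$, which tend to $\varphi$ almost everywhere. Inequality \eqref{eq.closed} passes to the limit, by dominated convergence on the left and Fatou's lemma on the right.
\end{proof}

The equality cases below rest on the fact that the law of $\varphi_0$ characterizes the model.

\begin{lm}\label{lm.rigid}
If an $\omega$-psh function $\varphi$ has the same law under $\mu$ as $\varphi_0$ under $\mu_0$, then a biholomorphic isometry identifies $(X,\omega,\varphi)$ with $(\PP^n,\omega_0,\varphi_0)$.
\end{lm}

\begin{proof}
We have $\max\varphi=0$. Choose coordinates centered at a maximum point, and a local potential $\psi=|z|^2+O(|z|^3)$ of $\omega$. Given $\delta\in(0,1)$, on a small ball $U$ centered at $0$ we have $\psi\leq(1+\delta)|z|^2$ and $\omega^n\geq(1-\delta)2^nn!\dd z$, where $\mathrm dz$ is Lebesgue measure. For $p>0$ the function $e^{p(\varphi+\psi)}$ is subharmonic and equals $1$ at the origin. Hence
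\[
\int_Xe^{p\varphi}\omega^n\geq(1-\delta)2^nn!\int_Ue^{-p(1+\delta)|z|^2}\dd z .
\]
It follows that $\liminf_{p\to\infty}p^n\int_Xe^{p\varphi}\omega^n\geq n!(2\pi)^n$. On the other hand, $p^n\int_Xe^{p\varphi}\dd\mu\to n!$ by \eqref{eq.model}. So $\int_X\omega^n\geq(2\pi)^n$, and (Z) identifies $(X,\omega)$ with $(\PP^n,\omega_0)$.

After a unitary transformation the maximum point is $[1:0:\dots:0]$. In the chart $\{z_1=1\}\simeq\C^n$ the function $G=\varphi-\varphi_0$ is plurisubharmonic, $G(0)=0$ and $\int G\dd\mu_0=0$. Its spherical means are nonnegative and nondecreasing, so they all vanish, and $G$ is harmonic. Since $G\leq-\varphi_0$, which grows logarithmically, Liouville's theorem gives $G\equiv0$.
\end{proof}

Theorem \ref{thm.main}, Proposition \ref{prop.S} and Lemma \ref{lm.rigid} together give the $S$-inequality.

\begin{cor}\label{cor.S}
Assume \eqref{eq.ric}. For every $\omega$-psh function $\varphi$, the domain $K_\varphi$ supports the $S\C$-inequality for $\nu$ and for $\beta$. In particular,
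\[
1-\nu(tK_\varphi)\leq\big(1-\nu(K_\varphi)\big)^{t^2},\qquad t\geq1 .
\]
Equality for some $t>1$ holds if and only if, up to a biholomorphic isometry, $(X,\omega)=(\PP^n,\omega_0)$ and $K_\varphi$ is a cylinder.
\end{cor}

\begin{cor}\label{cor.flat}
Every balanced pseudoconvex domain in $\C^N$ supports the $S\C$-inequality for the Gaussian measure and for the uniform measure on the ball.
\end{cor}

A convex rotationally symmetric set of positive measure differs by a null set from its interior, which is balanced and pseudoconvex. So Corollary \ref{cor.flat} includes Pe\l czy\'nski's conjecture. It also covers the sets $\{|F|<1\}$, where $F$ is a homogeneous holomorphic polynomial. It does not cover those Reinhardt sets from \cite{NT} which are not logarithmically convex.

\appendix

\section{Comparison of moments and convex functionals}

We keep assumption \eqref{eq.ric}. For $v=e^\varphi$ write $\|v\|_p=(\int v^p\dd\mu)^{1/p}$, with $\|v\|_0=\exp\int\varphi\dd\mu$ and $\|v\|_\infty=\max v$. Let $c_p$ be the corresponding quantity for $v_0=e^{\varphi_0}$. By \eqref{eq.model},
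\[
c_p=\Big(\prod_{j=1}^n\frac j{j+p}\Big)^{1/p},\qquad c_0=\exp\Big(-\sum_{j=1}^n\frac1j\Big),\qquad c_\infty=1 .
\]
The passage from dilations to moments follows an argument of S.~Szarek presented in \cite{LO}.

\begin{thm}\label{thm.moments}
Let $\varphi$ be $\omega$-psh and $-1<q<p\leq\infty$. Then
\[
\|e^\varphi\|_p\leq\frac{c_p}{c_q}\,\|e^\varphi\|_q .
\]
Equality holds if and only if $(X,\omega,\varphi)$ is the model, up to a biholomorphic isometry and a constant added to $\varphi$.
\end{thm}

\begin{proof}
By \eqref{eq.growth} there is $s_0$ such that $V(s)\geq s-s_0$ for all $s$. Hence, by \eqref{eq.V},
\[
s^N\mu(v\leq1/s)\leq s^N-V(s)^N\leq Ns_0s^{N-1}.
\]
Thus $0<\|v\|_q<\infty$ for all $q>-1$, and we may assume that $\|v\|_q=c_q$.

For positive numbers $x,x_0$ and $\rho>-1$, differentiation in $x$ shows that
\[
\int_0^\infty\frac{(s^N-x^{-N})_+-(s^N-x_0^{-N})_+}{s^{N+\rho+1}}\dd s=\frac N{N+\rho}\int_{x_0}^xy^{\rho-1}\dd y .
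\]
The integrand on the left has constant sign. So we may put $x=v$, $x_0=v_0$ and integrate with respect to $\mu\otimes\mu_0$. With $\Delta$ and $s_*$ as in Proposition \ref{prop.growth} for $R=1$, we find that
\[
I(\rho):=\int_0^\infty\Delta(s)s^{-N-\rho-1}\dd s
\]
converges absolutely and has the same sign as $\|v\|_\rho-c_\rho$. In particular $I(q)=0$.

If $\Delta\equiv0$, then Lemma \ref{lm.rigid} applies and we have equality. Suppose that $\Delta\not\equiv0$. Then $\Delta$ takes both signs, so $s_*<\infty$. For finite $p$,
\[
I(p)=\int_0^\infty\Delta(s)s^{-N-q-1}\big(s^{q-p}-s_*^{q-p}\big)\dd s<0,
\]
so $\|v\|_p<c_p$. If we had $\|v\|_\infty\geq1$, then $V$ would be positive on $(1,\infty)$, and \eqref{eq.growth} would give $\Delta\geq0$. Hence also $\|v\|_\infty<c_\infty$.
\end{proof}

Taking $p=\infty$ and $q=0$ or $q=-\alpha$ proves \eqref{eq.alpha}.

The next result extends the inequality of Lieb and Solovej \cite{LS}, which is the case where $X=\PP^n$, $p$ is an integer and $|z|^{2p}e^{p\varphi}$ is a sum of squared moduli of homogeneous polynomials of degree $p$.

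\begin{thm}\label{thm.convex}
Let $p>0$ and let $\varphi$ be $\omega$-psh with $\|e^\varphi\|_p=c_p$. Then for every continuous convex function $\Phi\colon[0,\infty)\to\R$,
\[
\int_X\Phi(e^{p\varphi})\dd\mu\leq\int_{\PP^n}\Phi(e^{p\varphi_0})\dd\mu_0 .
\]
\end{thm}

\begin{proof}
On a bounded interval, $\Phi$ is a uniform limit of sums of an affine function and positive multiples of functions $(\,\cdot-r^p)_+$. So it is enough to prove that
\[
F(r):=\int(v^p-r^p)_+\dd\mu-\int(v_0^p-r^p)_+\dd\mu_0\leq0,\qquad r\geq0 .
\]
Let $T(r)=\int(1-(r/v)^N)_+\dd\mu=(rV(1/r))^N$. In the model this equals $(1-r)_+^N$. Direct integration verifies, for each value of $v$, the identity
\[
(v^p-r^p)_+=\frac pNr^p\Big(1-\frac{r^N}{v^N}\Big)_++\frac{p(N+p)}N\int_r^\infty x^{p-1}\Big(1-\frac{x^N}{v^N}\Big)_+\dd x .
\]
Suppose that $\mu(v>r)\leq\mu_0(v_0>r)$ for some $r>0$. Theorem \ref{thm.main}, applied to $\varphi-\ln r$, gives $T(r)\leq(1-r)_+^N$. By Proposition \ref{prop.growth}, $T(x)\leq(1-x)_+^N$ for all $x\geq r$. The identity then shows that $F(r)\leq0$.

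Now $F$ is continuous on $[0,\infty)$ and locally Lipschitz on $(0,\infty)$, and almost everywhere
\[
F'(r)=-pr^{p-1}\big(\mu(v>r)-\mu_0(v_0>r)\big).
\]
By the previous paragraph, $F'<0$ almost everywhere on $\{F>0\}$. Since $F(0)=0$, this set is empty.
\end{proof}

Finally we turn to holomorphic sections. For real $d>0$ put $\binom{n+d}n=\prod_{j=1}^n(1+d/j)$.

\begin{cor}\label{cor.bergman}
Let $E$ be a Hermitian holomorphic vector bundle on $X$ whose curvature is at most $d\,\omega\otimes\mathrm{Id}$ in the sense of Griffiths, where $d>0$. Then for $f\in H^0(X,E)$ and $0<q<p<\infty$,
\[
\sup_X|f|\leq\left(\binom{n+pd/2}{n}\int_X|f|^p\dd\mu\right)^{1/p}\leq\left(\binom{n+qd/2}{n}\int_X|f|^q\dd\mu\right)^{1/q}.
\]
If $(f_j)$ is an orthonormal basis of $H^0(X,E)$ in $L^2(\mu)$, then
\[
\sum_j|f_j(x)|^2\leq\operatorname{rank}E\cdot\binom{n+d}n\qquad\text{for every }x\in X .
\]
Equality in any of these bounds, for one section $f\neq0$ or at one point $x$, implies that $(X,\omega)$ is biholomorphically isometric to $(\PP^n,\omega_0)$.
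\end{cor}

\begin{proof}
The curvature assumption gives $\ddb\ln|f|^2\geq-d\,\omega$ for $f\neq0$. Thus $\frac1d\ln|f|^2$ is $\omega$-psh, and the first two inequalities follow from Theorem \ref{thm.moments}, together with their equality cases. For $p=2$ the first one is \eqref{eq.bergman}. It bounds the squared norm of the evaluation map $H^0(X,E)\to E_x$ by $\binom{n+d}n$. The sum $\sum_j|f_j(x)|^2$ is the squared Hilbert--Schmidt norm of this map, so it is at most $\operatorname{rank}E$ times the squared operator norm. Equality at $x$ forces equality in \eqref{eq.bergman} for some $f\neq0$.
\end{proof}

Integrating over $X$ gives $\dim H^0(X,E)\leq\operatorname{rank}E\cdot\binom{n+d}n$. For $E=K_X^{-m}$ on a K\"ahler--Einstein manifold, this is the bound of \cite{LZ}.

\begin{remark}
Corollary \ref{cor.S} concerns the solid ball in the cone. The corresponding statement for its boundary would say that $s\mapsto s\,\mu(se^\varphi>1)^{1/n}$ grows at rate at least $1$ wherever it is positive. We do not know whether this stronger property follows from \eqref{eq.ric}. The factor $e^{Nw}$ in the weight of Lemma \ref{lm.horm} already uses all the available Ricci curvature.
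\end{remark}

\end{document}
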